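\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newcommand{\bA}{{\mathbb A}}
\newcommand{\bK}{{\mathbb K}}
\newcommand{\bN}{{\mathbb N}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ewt}{\mathrm{ewt}}

\newtheorem{defn}{Definition}[section]
\newtheorem{theorem}[defn]{Theorem}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}

\title[Effective Weights]{Effective Weights and Moduli of Singular Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove Pflueger's conjecture that the effective weight of a numerical semigroup of genus $g$ is at most $(g+1)^2/8$, and we find all the extremal semigroups for $g\geq 10$. We deduce that the moduli stack of integral curves of arithmetic genus $g$ has dimension $3g-3$ for $g\leq 15$ and $\lfloor g^2/8\rfloor+g-2$ for $g\geq 16$.
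\end{abstract}

\maketitle

A \emph{numerical semigroup} is a submonoid $S$ of $\bN=\{0,1,2,\ldots\}$ with finite complement. The elements of the complement are the \emph{gaps}, and their number $g$ is the \emph{genus}. The least element $m$ of $S^*=S\setminus\{0\}$ is the \emph{multiplicity}. The \emph{generators} are the elements of $S^*\setminus(S^*+S^*)$.

\begin{defn}
The {\em effective weight} $\ewt(S)$ is the number of pairs $(a,b)$ such that $a$ is a generator, $b$ is a gap and $a<b$.
\end{defn}

Pflueger introduces this number in \cite{Pf}, where he shows that it bounds the codimension of every component of the locus of pointed curves with Weierstrass semigroup $S$. On the strength of a computer search up to genus $50$, he conjectures that
$$\ewt(S)\leq \left\lfloor \frac{(g+1)^2}{8}\right\rfloor .$$
There are at most $m$ generators and exactly $g+1-m$ gaps above $m$, so the bound $(g+1)^2/4$ is immediate. The problem is to gain the factor of two.

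The same quantity occurs in an older circle of questions. Fix an algebraically closed field $\bK$ of any characteristic. Let $\cU_g$ be the stack of integral projective curves of arithmetic genus $g$ over $\bK$. It is open in the stack of all curves, hence algebraic and locally of finite type \cite[Moduli of Curves]{St}. Mumford constructs families of singular curves with about $g^2/8$ moduli, and concludes that not every curve can be smoothed \cite{Mu}. Pinkham and Greuel find further examples among unions of lines through a point \cite{Pi,Gr}. These constructions bound $\dim\cU_g$ from below. We know of no earlier matching upper bound.

There is a local version of this question. Let $B=\bK[[t_1]]\times\cdots\times\bK[[t_r]]$, with Jacobson radical $J$. For $\delta\geq1$ and $1\leq r\leq\delta+1$, let $T_{r,\delta}$ be the set of unital subalgebras $A\subseteq\bK+J$ that contain a power of $J$ and have codimension $\delta$ in $B$. These are the parametrised curve singularities with $r$ branches and delta invariant $\delta$. The conductor of $A$ has codimension at most $2\delta$ in $B$ \cite[Ch.~IV, no.~11]{Se}, so $A\supseteq J^{2\delta}$. Thus $T_{r,\delta}$ is a closed subset of a Grassmannian. Such varieties of subalgebras go back to Ishii, who calls them territories \cite{Is}.

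In this article we prove Pflueger's conjecture and compute the dimensions of $T_{r,\delta}$ and $\cU_g$. All intervals below are intervals of integers.

\begin{defn}
For integers $g,x\geq0$ put
$$\phi_g(x)=x(g+1-2x),\qquad \Phi_g(x)=\max\{\phi_g(0),\phi_g(1),\ldots,\phi_g(x)\}.$$
If $2x\leq g$, put $S_{g,x}=\{0\}\cup[m,2m-x-1]\cup[2m,\infty)$, where $m=g+1-x$.
\end{defn}

The semigroup $S_{g,x}$ has genus $g$ and effective weight $\phi_g(x)$. Since $8\phi_g(x)=(g+1)^2-(4x-g-1)^2$,
\begin{equation}\label{parabola}
\phi_g(x)\leq\left\lfloor (g+1)^2/8\right\rfloor,\quad\mbox{with equality if and only if } |4x-g-1|\leq2 .
\end{equation}
Here is the geometric result.

\begin{theorem}\label{thm1}
\begin{enumerate}
\item $\dim T_{r,\delta}=\Phi_\delta(\delta+1-r)$.
\item If $g\leq15$, then $\dim\cU_g=3g-3$. The closure of the locus of smooth curves is the only component of this dimension.
\item If $g\geq16$, then
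$$\dim\cU_g=\left\lfloor g^2/8\right\rfloor+g-2 .$$
The components of this dimension correspond to the (one or two) integers $x$ with $|4x-g|\leq2$. The general member of such a component is a rational curve with one singular point, formally isomorphic to $g+1-x$ lines through the origin of $\bA^{g+1-2x}$.
\end{enumerate}
\end{theorem}

The values near the threshold are listed in Appendix~\ref{table}. We derive Theorem~\ref{thm1} from the following refinement of Pflueger's conjecture.

\begin{theorem}\label{thm2}
Let $S$ be a numerical semigroup of genus $g$ and multiplicity $m$, and let $x=g+1-m$. Then
$$\ewt(S)\leq\Phi_g(x)\leq\left\lfloor \frac{(g+1)^2}{8}\right\rfloor .$$
If $g\geq10$ and $\ewt(S)=\Phi_g(x)$, then $S=S_{g,x}$. In particular, for $g\geq 10$ the semigroups of effective weight $\lfloor (g+1)^2/8\rfloor$ are precisely the $S_{g,x}$ with $|4x-g-1|\leq2$.
\end{theorem}

The proof needs no computer, and the restriction $g\geq10$ cannot be relaxed (see Section~\ref{small}).

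We take our approach from the work of Capdeboscq, Kirkina and Rumynin on subgroup growth \cite{CKR}. Following Ab\'ert, Nikolov and Szegedy \cite{ANS}, they pass to leading terms and bound the number of generators of a subalgebra by its codimension. Their improvement comes from an associative form: two subspaces whose product is not everything satisfy an orthogonality relation, so they cannot both be large \cite[Proposition 3.5]{CKR}. We apply this to the subalgebra of $\bK[t]$ spanned by the $t^s$, $s\in S$, with one form for each degree. For monomials the orthogonality relation is the classical pigeonhole argument showing that all gaps are less than $2g$. The new step is Lemma~\ref{three}(2), which uses it in many degrees at once: if small generators are crowded together, their sums occupy the residue classes that larger generators would need.

\section{Proof of Theorem~\ref{thm1}}

In this section we assume Theorem~\ref{thm2}. Its proof occupies Sections~\ref{small}--\ref{equality} and uses no geometry.

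We begin with Mumford's construction, for any number of branches. Let $0\leq y\leq\delta+1-r$ and $n=\delta+1-y$, and suppose $y\leq n$. As $n\geq r$, there is an ideal $I\subseteq J$ of codimension $n$ in $B$, and $\dim I/I^2=n$. If $I^2\subseteq V\subseteq I$ is any subspace with $\dim I/V=y$, then $\bK+V\in T_{r,\delta}$. These algebras form a Grassmannian of dimension $y(n-y)=\phi_\delta(y)$. If $y>n$, then $\phi_\delta(y)<0$. Hence
\begin{equation}\label{lower}
\dim T_{r,\delta}\geq\Phi_\delta(\delta+1-r).
\end{equation}
We write $G_{r,\delta}$ for the Grassmannian obtained from $I=J$. It consists of all $A\in T_{r,\delta}$ containing $J^2$.

\begin{lemma}\label{local}
Put $x=\delta+1-r$. Then $\dim T_{r,\delta}=\Phi_\delta(x)$. If $\delta\geq10$ and $4x\leq\delta+2$, then $G_{r,\delta}$ is the only component of this dimension, and its general point is the singularity of $r$ lines through the origin of $\bA^{r-x}$.
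\end{lemma}
\begin{proof}
We let the branches collide. Choose distinct $\lambda_1,\ldots,\lambda_r\in\bK$. For $s\in\bA^1$ put
$$f_s=\prod_{i=1}^r(t-s\lambda_i),\qquad R_s=\bK[t]/(f_s^{2\delta}),\qquad J_s=f_sR_s .$$
The $R_s$ form a vector bundle over $\bA^1$ with subbundles $J_s$ and $J_s^2$. Let $\cT$ be the set of pairs $(s,\fm)$, where $\fm\subseteq J_s$ is a subspace of codimension $x$ with $\fm^2\subseteq\fm$. It is closed in a Grassmann bundle over $\bA^1$. The map $\fm\mapsto\bK+\fm$ identifies the fibre over $1$ with $T_{r,\delta}$. The substitution $t\mapsto t/s$ then identifies the part of $\cT$ over $\bA^1\setminus\{0\}$ with $(\bA^1\setminus\{0\})\times T_{r,\delta}$.

Let $Z$ be a component of $T_{r,\delta}$, and let $\cZ$ be the closure of $(\bA^1\setminus\{0\})\times Z$ in $\cT$. It is irreducible, and proper and dominant over $\bA^1$. So its fibre $Z_0$ over $0$ is non-empty and $\dim Z_0=\dim Z$. A point of $Z_0$ is a subalgebra $A$ of codimension $\delta$ in $\bK[[t]]$ with
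$$t^{2r\delta}\bK[[t]]\subseteq A\subseteq\bK+t^r\bK[[t]].$$
The orders of its non-zero elements form a numerical semigroup $S$ of genus $\delta$ and multiplicity $m\geq r$.

The points with a given $S$ form the intersection of $Z_0$ with a Schubert cell. For each $a\in S^*$ the algebra $A$ has a unique element of the form $t^a+\sum\xi_{ab}t^b$, where $b$ runs over the gaps greater than $a$, and the $\xi_{ab}$ are coordinates on the cell. Products of the elements attached to the generators have every order in $S^*$, so these elements determine $A$. Thus the intersection admits an injective morphism to $\bA^{\ewt(S)}$. By Theorem~\ref{thm2}, some $S$ occurring in $Z_0$ satisfies
\begin{equation}\label{chain}
\dim Z\leq\ewt(S)\leq\Phi_\delta(\delta+1-m)\leq\Phi_\delta(x).
\end{equation}
Together with (\ref{lower}) this gives the first claim.

Now let $\delta\geq10$, $4x\leq\delta+2$ and $\dim Z=\Phi_\delta(x)$, so that equality holds throughout (\ref{chain}). Since $\phi_\delta(y)-\phi_\delta(y-1)=\delta+3-4y$, the function $\phi_\delta$ is strictly increasing on $[0,x]$. Hence $m=r$, and $S=S_{\delta,x}$ by Theorem~\ref{thm2}. We have $3x\leq\delta$, that is, $r\geq2x+1$. Therefore
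$$S^*+S^*=[2r,4r-2x-2]\cup[3r,\infty)=[2r,\infty),$$
and $\fm^2=J_0^2$ at a point of $Z_0$. Surjectivity of $\fm\otimes\fm\to J_s^2$ is an open condition on $\cZ$, so it holds at a general point of $Z$. It follows that $Z\subseteq G_{r,\delta}$, whence $Z=G_{r,\delta}$.

Finally, write a general point of $Z$ as $\bK\oplus V\oplus J^2$ with $V\subseteq\bigoplus_i\bK t_i$ of dimension $r-x$. The surjectivity just proved gives $V^2=\bigoplus_i\bK t_i^2$, and so $V^k=\bigoplus_i\bK t_i^k$ for all $k\geq2$. Thus the algebra is the complete local ring of $r$ lines through the origin of $V^*$.
\end{proof}

This proves part (1). If $y\leq\delta+1-r$, then $r+\phi_\delta(y)\leq\delta+1+\phi_{\delta-1}(y)$, with equality exactly when $y=\delta+1-r$. So (\ref{parabola}) gives
\begin{equation}\label{onepoint}
r+\dim T_{r,\delta}\leq 3\delta+\varepsilon(\delta),\qquad\mbox{where }\ \varepsilon(\delta)=\lfloor\delta^2/8\rfloor-2\delta+1 .
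\end{equation}
Equality holds if and only if $r=\delta+1-x$ with $|4x-\delta|\leq2$.

We now sort curves by their normalisations (cf.\ the finer stratification in \cite{BGS}). Fix $h\geq0$ and pairs $(r_1,\delta_1),\ldots,(r_k,\delta_k)$ with $\delta_i\geq1$, $1\leq r_i\leq\delta_i+1$ and $h+\sum\delta_i=g$. There are finitely many such choices, including $k=0$. Put $r=\sum r_i$. The stack $\cM_{h,r}$ of smooth curves $C$ of genus $h$ with $r$ distinct marked points is irreducible of dimension $3h-3+r$. This remains true when the automorphism groups are infinite.

Split the marked points into consecutive blocks $D_1,\ldots,D_k$ of sizes $r_1,\ldots,r_k$. Let $\cY$ classify such a curve together with, for each $i$, a subalgebra $A_i$ of codimension $\delta_i$ in $\mathcal O_C/\mathcal O_C(-2\delta_iD_i)$ whose elements are constant on $D_i$. The morphism $\cY\to\cM_{h,r}$ is projective, and its fibres are $\prod T_{r_i,\delta_i}$ up to nilpotents. By (\ref{onepoint}),
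\begin{equation}\label{stratum}
\dim\cY=3h-3+\sum_i(r_i+\dim T_{r_i,\delta_i})\leq3g-3+\sum_i\varepsilon(\delta_i).
\end{equation}

Pinching \cite{Fe} replaces the ring of functions on an affine neighbourhood of the marked points by the preimage of $\prod A_i$. In a family this preimage is the kernel of a surjection from a flat module onto a locally free module over the base. Hence it is flat and commutes with base change, and we obtain a morphism $\cY\to\cU_g$. Every integral curve arises in this way from its normalisation, and isomorphisms of curves lift uniquely to normalisations. So the images of the stacks $\cY$ cover $\cU_g$. Moreover, a geometric fibre has finitely many points (numberings of the branches), without automorphisms, so it has dimension zero. Thus $\dim\cU_g=\max\dim\cY$, and the components of this dimension are the closures of the images of the components of the $\cY$ of the same dimension.

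We have $\varepsilon(\delta)<0$ for $1\leq\delta\leq15$, so (\ref{stratum}) proves part (2). For $\delta\geq16$ the function $\varepsilon$ is positive and strictly increasing, and $\varepsilon(\delta+\delta')>\varepsilon(\delta)+\varepsilon(\delta')$ if $\delta,\delta'\geq16$. Hence for $g\geq16$
$$\dim\cY\leq3g-3+\varepsilon(g)=\lfloor g^2/8\rfloor+g-2,$$
with equality exactly when $h=0$, $k=1$ and $r=g+1-x$ with $|4x-g|\leq2$. By Lemma~\ref{local}, such a $\cY$ has one component of top dimension, the bundle of Grassmannians $G_{r,g}$ over $\cM_{0,r}$. Different values of $x$ give disjoint constructible images, hence different components of $\cU_g$. This proves part (3).

\section{Small gaps and small genera}\label{small}

From now on $S$, $g$, $m$ and $x$ are as in Theorem~\ref{thm2}. Thus $x$ is the number of gaps greater than $m$. We put $N=g+1=m+x$ and drop the subscript from $\phi_g$ and $\Phi_g$. By (\ref{parabola}) we have $\Phi(x)\leq\lfloor N^2/8\rfloor$, and
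\begin{equation}\label{plateau}
\Phi(x)=\lfloor N^2/8\rfloor\quad\mbox{if } 4x>N .
\end{equation}

Suppose that all gaps are less than $2m$. Only the $m-x$ elements of $S\cap[m,2m-1]$ can then contribute to the effective weight, so $\ewt(S)\leq x(m-x)=\phi(x)$. Equality means that they precede all $x$ gaps in this interval, that is, $S=S_{g,x}$. This proves Theorem~\ref{thm2} for such semigroups.

In small genus there are other extremal semigroups. For $g\geq5$ the semigroup generated by $4$, $6$ and $2g-3$ has as its gaps $1,2,3$, the odd numbers from $5$ to $2g-5$, and $2g-1$. Its genus is $g$ and its effective weight is $(g-3)+(g-4)+1=2g-6$. This equals $\lfloor(g+1)^2/8\rfloor$ for $5\leq g\leq9$.

\section{Proof of Theorem~\ref{thm2}: the Inequality}\label{general}

The following is the counterpart of \cite[Proposition 3.5]{CKR}.

\begin{prop}\label{form}
Let $b$ be an integer and $I$ an interval such that $I$ and $b-I$ consist of positive integers. If $|S\cap I|+|S\cap(b-I)|>|I|$, then $b\in S^*+S^*$.
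\end{prop}
\begin{proof}
Let $\eta(f_1,f_2)$ be the coefficient of $t^b$ in $f_1f_2$. This associative form on $\bK[t]$ pairs the span of the $t^i$, $i\in I$, perfectly with the span of the $t^j$, $j\in b-I$. If $b\notin S^*+S^*$, the two subspaces spanned by the monomials with exponents in $S$ are orthogonal. Their dimensions then add up to at most $|I|$.
\end{proof}

By Section~\ref{small} we may assume that the largest gap $F$ exceeds $2m$. Then $F-m$ is a gap greater than $m$. Let $a_1<\cdots<a_e$ be the generators less than $F$. We use the following numbers:
\begin{itemize}
\item $p\geq1$ is the number of generators less than $F-m$;
\item $\tau\geq1$ is the number of gaps in $[F-m+1,F]$;
\item $\kappa$ is the number of $w\in S^*+S^*$ with $w<F$ and $w-m\notin S$;
\item $\gamma_i$ is the number of gaps in $[m,a_i]$.
\end{itemize}

The interval $[F-m+1,F]$ meets each residue class modulo $m$ once. So exactly $m-\tau$ classes contain an element of $S^*$ less than $F$. The least elements of $S^*$ in these classes are the $a_i$ and the elements counted by $\kappa$. Hence
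\begin{equation}\label{classes}
e+\kappa+\tau=m .
\end{equation}

\begin{lemma}\label{three}
\begin{enumerate}
\item $x\geq p+\tau$.
\item $\gamma_i\geq i-1-\kappa$ for all $i\leq p$.
\item The interval $[m,2m-1]$ contains at least $p$ gaps. If $i>m-p$, then $a_i>2m$ and $\gamma_i\geq p$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $z\geq m$ let $X(z)$ be the number of elements of $S$ in $[m,z]$ minus the number of gaps there. Proposition~\ref{form} with $I=[m,z]$ and $b=z+m$ shows that
\begin{equation}\label{walk}
X(z)>0\ \Longrightarrow\ z+m\in S^*+S^* .
\end{equation}

(1) As $F$ is a gap, $X(F-m)\leq0$. So $[m,F-m]$ contains at least $p$ gaps, and $\tau$ more gaps follow.

(2) We have $X(a_i)\geq i-\gamma_i$. As $z$ runs from $a_i$ to $F-m$, the function $X$ moves by steps $\pm1$ and ends at a non-positive value. For each $v$ with $1\leq v<X(a_i)$, let $z_v$ be the first $z>a_i$ with $X(z)=v$. Then $z_v<F-m$. Also $z_v$ is a gap, because $X$ decreases there. By (\ref{walk}), the element $z_v+m$ is counted by $\kappa$. Hence $\kappa\geq X(a_i)-1\geq i-\gamma_i-1$.

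(3) Let $I=[m,2m-1]$. The interval $F-I=[F-2m+1,F-m]$ contains an element of $S$ congruent modulo $m$ to each of $a_1,\ldots,a_p$, and these classes are distinct. As $F$ is a gap, Proposition~\ref{form} gives $|S\cap I|\leq m-p$. Both claims follow, since $2m$ is not a generator.
\end{proof}

The generator $a_i$ contributes $x-\gamma_i$ to the effective weight, and this is at most $\tau$ if $i>p$. So (\ref{classes}) gives
\begin{equation}\label{basic}
\ewt(S)\leq px-\sum_{i=1}^p\gamma_i+\tau(m-p-\kappa-\tau).
\end{equation}
Put $q=\min(p,m-p)\geq1$ and $u=\max(q-\kappa,0)$. By Lemma~\ref{three},
\begin{equation}\label{gammas}
\sum_{i=1}^q\gamma_i\geq\sum_{i=1}^q\max(i-1-\kappa,0)=\binom u2,\qquad \sum_{i=q+1}^p\gamma_i\geq p(p-q).
\end{equation}
We write $\binom z2=z(z-1)/2$ for every integer $z$, so that $\binom z2\geq0$. Put
$$\Delta=\binom u2-\tau(u-\tau)=\binom\tau2+\binom{u-\tau}2\geq0 .$$
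Substituting (\ref{gammas}) and $\kappa\geq q-u$ into (\ref{basic}), we obtain
\begin{equation}\label{master}
\ewt(S)\leq p(x-p+q)+\tau(m-p-q)-\Delta .
\end{equation}
There are three cases.

{\bf Case 1:} $p<\tau$. We discard $\kappa$ and the $\gamma_i$ from (\ref{basic}). Since $\tau<x$ by Lemma~\ref{three}(1),
$$\ewt(S)\leq px+\tau(m-p-\tau)=\phi(\tau)-(\tau-p)(x-\tau)<\phi(\tau)\leq\Phi(x).$$

{\bf Case 2:} $\tau\leq p\leq m/2$. Here $q=p$, and $x\geq2\tau$ by Lemma~\ref{three}(1). Inequality (\ref{master}) reads
\begin{equation}\label{case2}
\ewt(S)\leq\frac{mx-(m-2p)(x-2\tau)}2-\Delta\leq\frac{mx}2=\frac{N^2-(m-x)^2}8 .
\end{equation}
If $4x\leq N$, then $3x\leq m$ and $mx/2<x(m-x)=\phi(x)$, so $\ewt(S)<\Phi(x)$. If $4x>N$, then $\ewt(S)\leq\lfloor N^2/8\rfloor=\Phi(x)$ by (\ref{plateau}).

{\bf Case 3:} $p>m/2$. Here $q=m-p$, and $p<x$ by Lemma~\ref{three}(1). Inequality (\ref{master}) reads
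\begin{equation}\label{case3}
\ewt(S)\leq p(N-2p)-\Delta=\phi(p)-\Delta\leq\Phi(x).
\end{equation}

This proves the inequality in Theorem~\ref{thm2}, and with it Pflueger's conjecture.

\section{Proof of Theorem~\ref{thm2}: Equality}\label{equality}

We keep the notation of Section~\ref{general}, including the assumption $F>2m$. Suppose that $N\geq11$ and $\ewt(S)=\Phi(x)$. In view of Section~\ref{small}, it suffices to reach a contradiction.

We must be in Case 2 with $4x>N$, or in Case 3, where $x>m/2$ also gives $4x>N$. Thus
$$\ewt(S)=\lfloor N^2/8\rfloor\geq(N^2-4)/8 .$$
In both cases the right-hand side of (\ref{master}) is an integer not exceeding $N^2/8-\Delta$. So $\Delta=0$, and equality holds in (\ref{master}) and hence in (\ref{gammas}). This means that
$$\tau=1,\qquad u\in\{1,2\},\qquad\kappa=q-u,$$
$$\gamma_1=\cdots=\gamma_{q-1}=0,\qquad\gamma_q=u-1,\qquad\gamma_{q+1}=\cdots=\gamma_p=p .$$

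If $a_q>2m$, there would be at least $m-1$ generators before $a_q$, contrary to $q\leq m/2$. So $a_q<2m$, and
$$a_i=m+i-1\ \ (i<q),\qquad a_q=m+q+u-2 .$$
Adding these generators in pairs, we find that
\begin{equation}\label{sums}
m+1\in S\ \mbox{ and }\ [2m,2m+2q-2]\subseteq S^*+S^*\qquad\mbox{if $q\geq3$ or $(q,u)=(2,1)$.}
\end{equation}
We also use the implication
\begin{equation}\label{closing}
m+1\in S\ \mbox{ and }\ [2m,3m-2]\subseteq S\ \Longrightarrow\ F=3m-1 .
\end{equation}
Indeed, adding $m$ and $m+1$ to the interval gives $[3m,4m-1]\subseteq S$.

\subsection{$p\leq m/2$}
By (\ref{case2}),
$$(m-x)^2+4(m-2p)(x-2)\leq4,$$
and both terms are non-negative. So $|m-x|\leq2$. Since $m+x\geq11$, both $m$ and $x$ are at least $5$. It follows that $m=2p$ and $q=p\geq3$.

By (\ref{sums}) and (\ref{closing}), the only gap above $2m$ is $3m-1$. The interval $[m,2m-1]$ contains $a_1,\ldots,a_p$, hence at most $p$ gaps. Thus $5\leq x\leq p+1$. Then $m-x\geq p-1\geq3$, a contradiction.

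\subsection{$p>m/2$}
By (\ref{case3}) and (\ref{parabola}) we have $|4p-N|\leq2$, so $p\geq3$. Lemma~\ref{three}(3) and the equality $\gamma_p=p$ show that
$$S\cap[m,2m-1]=\{a_1,\ldots,a_q\},\qquad a_{q+1}>2m,\qquad [2m,a_p]\subseteq S .$$
Moreover, $F>a_p+m>3m$.

{\bf Case (a):} $q\geq3$ or $(q,u)=(2,1)$. By (\ref{sums}), the $p-q$ generators $a_{q+1},\ldots,a_p$ exceed $2m+2q-2$. Hence $a_p\geq2m+p+q-2=3m-2$. Now (\ref{closing}) contradicts $F>3m$.

{\bf Case (b):} $q=u=2$. Here $\kappa=0$, $m=p+2\geq5$ and $S\cap[m,2m-1]=\{m,m+2\}$. So $m+4$ is a gap, and $2(m+2)<F$ is counted by $\kappa$, a contradiction.

{\bf Case (c):} $q=1$. Here $m=p+1\geq4$ and $a_p\geq2m+p-1=3m-2$. Thus $S$ contains $[2m,3m-2]$ and also $5m-1=(2m+1)+(3m-2)$. The only possible gaps above $2m$ are $3m-1$ and $4m-1$. Hence $x\leq p+2$ and $N\leq2p+3<4p-2$, a contradiction.

The proof of Theorem~\ref{thm2} is complete.

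\appendix
\section{Maximal effective weights and dimensions near genus 16}\label{table}
Column 2 gives the largest effective weight in genus $g$. Column 5 describes the general curve in each top-dimensional component of $\cU_g$. A pair $(r,n)$ stands for a rational curve whose singularity is $r$ lines through the origin of $\bA^n$.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|c|}\hline
$g$ & $\max\ewt$ & $3g-3$ & $\dim\cU_g$ & general curve\\ \hline
14 & 28 & 39 & 39 & smooth\\
15 & 32 & 42 & 42 & smooth\\
16 & 36 & 45 & 46 & $(13,9)$\\
17 & 40 & 48 & 51 & $(14,10)$\\
18 & 45 & 51 & 56 & $(15,11)$ and $(14,9)$\\
19 & 50 & 54 & 62 & $(15,10)$\\
20 & 55 & 57 & 68 & $(16,11)$\\ \hline
\end{tabular}
\end{center}

\end{document}
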